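\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\FL}{(-\Delta)^{\sigma}}
\newcommand{\T}{T^{\ast}}

\begin{document}

\title[Optimal H\"older estimates]{Optimal H\"older Estimates and Analyticity in Time for Singular Non-local Parabolic Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the regularity, before extinction, of bounded non-negative solutions of the Dirichlet problem for $u_t+\FL u^m=0$, for every $0<m<1$ and also for every $m>1$. In an arbitrary bounded open set, the quotient of $u^m$ by the torsion function is analytic in time with values in $L^\infty$. In a smooth domain, $u^m/\operatorname{dist}(\cdot,\partial\Omega)^\sigma$ has H\"older--Zygmund exponent exactly $\sigma+\sigma/m$, unless $\sigma/m$ is an integer, in which case it is smooth. For $\frac{n-2\sigma}{n+2\sigma}<m<1$ we obtain the optimal H\"older exponents across the extinction time, and convergence in relative error to a single profile with no assumption on the boundary. For $n>2\sigma$ and small $m$, we show that the H\"older exponent can drop to $O(m)$ at extinction.
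\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Cauchy--Dirichlet problem
\begin{equation}\label{eq-u}
\begin{cases}
u_t+Lu^m=0 &\text{in }\Omega\times(0,\infty),\\
u=0 &\text{in }(\R^n\setminus\Omega)\times(0,\infty),\\
u(\cdot,0)=u_0, & 0\le u_0\in L^\infty(\Omega),\quad u_0\not\equiv0,
\end{cases}
\end{equation}
where $\Omega\subset\R^n$ is bounded and open, $n\ge1$, and
\begin{equation}\label{eq-K}
Lf(x)=\mathrm{P.V.}\int_{\R^n}(f(x)-f(y))K(x,y)\,dy,\qquad
\Lambda^{-1}\le K(x,y)|x-y|^{n+2\sigma}\le\Lambda .
\end{equation}
Here $0<\sigma<1$, and $K$ is symmetric and measurable. The model case is $L=\FL$ in the singular range $0<m<1$. The energy of $L$ is
\[
\cE(f,g)=\frac12\iint(f(x)-f(y))(g(x)-g(y))K(x,y)\,dx\,dy,\qquad \cE(f)=\cE(f,f),
\]
and $V$ is the completion of $C_c^\infty(\Omega)$ in the norm $\cE(f)^{1/2}$. The \emph{torsion function} is the solution $\Phi\in V$ of $L\Phi=1$ in $\Omega$.

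For the Laplacian, the study of extinction profiles goes back to Berryman and Holland \cite{BH}. DiBenedetto, Kwong and Vespri \cite{DKV} proved the global Harnack principle. The optimal boundary regularity in smooth domains was found by Jin and Xiong \cite{JX1,JX2} for $m<1$, and by Jin, Ros-Oton and Xiong \cite{JRX} for $m>1$. Uniqueness of the profile and sharp rates are proved in \cite{FS,BF,CMS}.

For $L=\FL$ and
\[
m_\ast:=\frac{n-2\sigma}{n+2\sigma}<m<1,
\]
Kim and Lee \cite{KL} proved an interior $C^\beta$ estimate with an unspecified $\beta>0$. They deduced locally uniform convergence to extinction profiles along subsequences. Interior regularity has since been extended to other nonlinearities and to rough kernels \cite{PQR,KLP}, and smoothness of positive solutions in the whole space is proved in \cite{VPQR}. In bounded domains, Bonforte, Ibarrondo and Ispizua \cite{BII} obtained smoothing effects and upper boundary estimates. In regular domains and for $m_\ast<m<1$, Akagi and Salin \cite{AS} proved convergence to a single profile, and K\"onig and Yu \cite{KY} proved a global Harnack estimate and convergence in relative error. For a non-degenerate profile, \cite{KY} also gives the linearized rate in the energy norm, and a slower rate in the uniform norm.

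For $m>1$, Bonforte, Figalli and Ros-Oton \cite{BFR} proved the global Harnack principle, the $C^\sigma$ estimate for $u^m$, and interior $C^\infty_x$ and $C^{1,\alpha}_t$ regularity. Recently Huo, Jin and Xiong \cite{HJX} showed that $u^m/d^\sigma\in C^\alpha(\overline\Omega)$ for some $\alpha\in(0,\sigma)$, where $d$ is the distance to the boundary. We know of no earlier result, for $m<1$ or $m>1$, which gives the optimal exponent for this quotient or its smoothness in time.

We work with $v=u^m$ and $p=1/m$, so that
\begin{equation}\tag{P}\label{eq-v}
(v^p)_t+Lv=0\quad\text{in }\Omega\times(0,\infty),\qquad v=0\quad\text{outside }\Omega .
\end{equation}
Throughout, $v$ is the unique weak solution (Definition \ref{def-weak}). Its extinction time $\T$ is finite if $m<1$ and infinite if $m>1$. The two main theorems are the following.

\begin{thm}[Analyticity in time]\label{thm-1}
Let $\Omega$ be any bounded open set, let $L$ satisfy \eqref{eq-K}, and let $m>0$, $m\neq1$.
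\begin{enumerate}[\rm(i)]
\item On each compact subinterval of $(0,\T)$ we have $C^{-1}\Phi\le v\le C\Phi$.
\item The map $t\mapsto v(t)/\Phi$ is real analytic from $(0,\T)$ into $L^\infty(\Omega)$. In particular, $|\partial_t^jv|\le C^{j+1}j!\,\Phi$ for all $j\ge0$ on each compact subinterval.
\item If $m<1$, there is $\beta>0$, independent of $\Omega$ and $u_0$, such that $(\T-t)^{-\beta}\|v(t)/\Phi\|_\infty$ is non-increasing on $[\T/2,\T)$.
\end{enumerate}
\end{thm}

\begin{thm}[Optimal H\"older regularity]\label{thm-2}
Let $L=\FL$, $m>0$, $m\ne1$, and $\gamma=\sigma+\sigma/m$. Then $v\in C^\infty(\Omega\times(0,\T))$, and the following hold on $(0,\T)$.
\begin{enumerate}[\rm(i)]
\item If $\partial\Omega\in C^{1,1}$, then $v$ is comparable to $d^\sigma$ locally uniformly in $t$, and $t\mapsto v(t)$ is analytic with values in $C^\sigma(\R^n)$.
\item If $\partial\Omega\in C^\infty$, then $t\mapsto v(t)/d^\sigma$ is analytic with values in the H\"older--Zygmund space $C^\gamma_\ast(\overline\Omega)$. If $\sigma/m$ is an integer, it is analytic with values in $C^j(\overline\Omega)$ for every $j$.
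\item Let $\partial\Omega\in C^\infty$, $\sigma/m\notin\mathbb N$ and $x_0\in\partial\Omega$. For all $t$ outside a discrete subset of $(0,\T)$, no polynomial $P$ satisfies
\[
v(x,t)/d(x)^\sigma=P(x)+o(|x-x_0|^\gamma)\qquad\text{as }\Omega\ni x\to x_0 .
\]
\end{enumerate}
\end{thm}

Thus the exponent $\gamma$ cannot be improved for any solution when $\sigma/m\notin\mathbb N$. If in addition $\gamma$ is an integer, $C_\ast^\gamma$ cannot be replaced by $C^\gamma$.

In the range of \cite{KL}, the estimates continue up to extinction. Put $\kappa=m/(1-m)$.

\begin{thm}[Behaviour at extinction]\label{thm-3}
Let $\Omega$ and $L$ be as in Theorem \ref{thm-1}, and let $\max\{m_\ast,0\}<m<1$.
\begin{enumerate}[\rm(i)]
\item For $\T/2\le t<\T$ and $j\ge0$,
\[
v\ge c(\T-t)^\kappa\Phi,\qquad |\partial_t^jv|\le C^{j+1}j!\,(\T-t)^{\kappa-j}\Phi .
\]
\item If $L=\FL$ and $\partial\Omega\in C^{1,1}$, then for $x,y\in\R^n$ and $t,s\ge t_0>0$,
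\[
|v(x,t)-v(y,s)|\le C(t_0)\big(|x-y|^\sigma+|t-s|^{\min\{1,\kappa\}}\big).
\]
Neither exponent can be increased.
\item There are $\e>0$ and a solution $\vp\in V$ of $L\vp=\frac1{1-m}\vp^{p}$, comparable to $\Phi$, such that
\[
\Big\|\frac{v(t)}{(\T-t)^\kappa\vp}-1\Big\|_\infty=O\big(|\log(\T-t)|^{-\e}\big)\qquad\text{as }t\uparrow\T .
\]
Suppose that $\lambda=0$ is not an eigenvalue of $L\psi=p(\lambda+\frac1{1-m})\vp^{p-1}\psi$, $\psi\in V$. Then the left side is $O((\T-t)^{\lambda_+})$, where $\lambda_+$ is the least positive eigenvalue.
\end{enumerate}
\end{thm}

One might hope that the $C^\sigma$ estimate survives at $t=\T$ for all $m$. This is false, even in the interior.

\begin{thm}[Loss of regularity at extinction]\label{thm-4}
Let $n>2\sigma$, $L=\FL$ and $0<m<m_\ast$. Let $\Omega$ be a ball centred at $0$, and let $u_0$ be radially non-increasing. Then $(\T-t)^{-\kappa}\|v(t)\|_\infty$ is unbounded. Moreover, there is $C_\ast=C_\ast(n,\sigma)$ such that, if $C_\ast m<\alpha\le1$, then
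\[
\lim_{t\uparrow\T}\,[v(t)]_{C^{0,\alpha}(B_r)}=\infty\qquad\text{for every }r>0 .
\]
\end{thm}

For $m\le m_\ast$ we do not determine the exact exponents at the instant $\T$. The value $m=m_\ast$ is covered by Theorems \ref{thm-1} and \ref{thm-2} only.

Since $\partial\Omega$ is arbitrary, we avoid localization in space and prove regularity in time first. The quotient $h=v/\Phi$ solves $ph^{p-1}h_t+\cA h=0$, where $\cA$ is the generator of a Dirichlet form satisfying a Sobolev inequality. The main step is Lemma \ref{lem-osc}. It shows that this structure, together with the one-sided B\'enilan--Crandall bound on $h_t$, makes $h$ continuous in time in the norm of $L^\infty$. Its proof inserts the square root of the heat kernel into Moser's logarithmic estimate, and controls the cost on average over all scales by Nash's entropy. Monotonicity in time is also used to handle rough coefficients, in a Euclidean setting, in \cite{BDD}. Maximal regularity and Angenent's parameter trick \cite{An} then turn continuity into analyticity, and regularity in space becomes an elliptic question.

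Section 2 collects the properties of $L$ and constructs $\cA$. Section 3 deals with weak solutions and the bound $v\asymp\Phi$. Theorems \ref{thm-1} and \ref{thm-2} are proved in Section 4, and Theorems \ref{thm-3} and \ref{thm-4} in Section 5.

\medskip
\noindent\textbf{Notations:}
\begin{itemize}
\item $p=1/m$ and $\kappa=1/(p-1)$, so that $p\kappa=\kappa+1=1/(1-m)$. The \emph{data} are $n,\sigma,\Lambda,m,\Omega$. Unless otherwise stated, constants may also depend on the solution.
\item Functions on $\Omega$ are extended by zero, and inequalities hold almost everywhere. We write $f=f_+-f_-$ and $B_r=\{|x|<r\}$.
\item $G=L^{-1}:V'\to V$ and $d\mu=\Phi^{p+1}dx$. The norms of $L^q(\Omega)$ and $L^q(\mu)$ are $\|\cdot\|_q$ and $\|\cdot\|_{q,\mu}$.
\item In a smooth domain, $d\in C^\infty(\overline\Omega)$ is positive in $\Omega$ and equals $\operatorname{dist}(\cdot,\partial\Omega)$ near the boundary. The space $C_\ast^\alpha=B^\alpha_{\infty,\infty}$ equals $C^\alpha$ for non-integer $\alpha>0$.
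\end{itemize}

\section{Properties of the Non-local Operator}

\subsection{Basic inequalities}
The pair $(\cE,V)$ is a Dirichlet form on $L^2(\Omega)$. The space $V$ embeds compactly in $L^2(\Omega)$, and continuously in $L^r(\Omega)$ for some $r>2$. The semigroup $S_\tau=e^{-\tau L}$ is dominated by the corresponding semigroup on $\R^n$. By \cite{CK} and scaling, its kernel therefore satisfies
\begin{equation}\label{eq-heat}
0\le S_\tau(x,y)\le C(n,\sigma,\Lambda)\min\{\tau^{-n/2\sigma},\ \tau K(x,y)\}.
\end{equation}
We have $G=\int_0^\infty S_\tau\,d\tau$, and $\|S_\tau\|_{L^1\to L^\infty}$ decays exponentially as $\tau\to\infty$. Hence
\begin{equation}\label{eq-G}
G:L^{q_1}\to L^{q_2}\ \text{ is bounded if }\ 1\le q_1\le q_2\le\infty,\quad \frac1{q_1}-\frac1{q_2}<\frac{2\sigma}n .
\end{equation}
In particular, $\Phi=G1$ is bounded. Directly from the definition of $\cE$,
\begin{equation}\label{eq-cross}
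\cE(f,f_+)=\cE(f_+)+\iint f_+(x)f_-(y)K(x,y)\,dx\,dy\qquad(f\in V).
\end{equation}

We also use the inequalities of Picone and of Stroock--Varopoulos. Let $\cD$ be a symmetric Dirichlet form on $\Omega$. If $w,\rho\ge0$ and $\phi$ are bounded elements of its domain and $\e>0$, then
\begin{equation}\label{eq-picone}
\cD\Big(w,\frac{\phi^2}{w+\e}\Big)\le\cD(\phi),\qquad
4\,\cD\big(\sqrt{1+\rho}-1\big)\le\cD\big(\rho,\log(1+\rho)\big).
\end{equation}
To see this, recall that the semigroup exhibits $\cD$ as a limit of forms
\[
\iint(f(x)-f(y))(g(x)-g(y))\,dJ+\int fg\,dJ'
\]
with non-negative measures $J,J'$. For these, \eqref{eq-picone} follows from $(a-b)(\xi^2/a-\eta^2/b)\le(\xi-\eta)^2$ and $4(\sqrt a-\sqrt b)^2\le(a-b)\log(a/b)$, valid for $a,b>0$.

\subsection{Hopf lemma}
As in \cite{Ku,BFR}, the positivity of the kernel gives lower bounds at no geometric cost.

\begin{lemma}[Hopf lemma]\label{lem-hopf}
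Let $Z\in V\cap L^\infty$ satisfy $Z\ge0$, $Z\not\equiv0$ and $LZ\ge-AZ^p$ for a constant $A\ge0$. Then $Z\ge\delta\Phi$ for some $\delta>0$. Moreover, with $c>0$ depending only on the data,
\begin{equation}\label{eq-hopf}
Gf\ge c\,\Phi\int f\Phi\,dx\qquad(0\le f\in L^\infty).
\end{equation}
\end{lemma}
\begin{proof}
On $\Omega\times\Omega$ we have $K\ge\e_0:=\Lambda^{-1}(\operatorname{diam}\Omega)^{-n-2\sigma}$. Let $g=\delta\Phi-Z$. By \eqref{eq-cross},
\[
\cE(g_+)+\e_0\big(\|Z\|_1-\delta\|\Phi\|_1\big)\int g_+\le\cE(g,g_+)\le\big(\delta+A\delta^p\|\Phi\|_\infty^p\big)\int g_+ .
\]
So $g_+=0$ as soon as $\delta(1+\e_0\|\Phi\|_1)+A\delta^p\|\Phi\|^p_\infty\le\e_0\|Z\|_1$. For \eqref{eq-hopf}, take $Z=Gf$ and $A=0$, and note that $\|Gf\|_1=\int f\Phi$.
\end{proof}

\subsection{The weighted form}
Apply the first inequality in \eqref{eq-picone} to $\cE$, with $w=\Phi$ and $\phi=f\in C_c^\infty(\Omega)$, and let $\e\to0$. This shows that $\Phi>0$ almost everywhere and, by density, that
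\begin{equation}\label{eq-hardy}
\int_\Omega\frac{f^2}{\Phi}\,dx\le\cE(f)\qquad(f\in V).
\end{equation}
Define $W=\{h:\Phi h\in V\}$ and $\cQ(h,k)=\cE(\Phi h,\Phi k)$.

\begin{lemma}[Sobolev inequality]\label{lem-sob}
The pair $(\cQ,W)$ is a Dirichlet form on $L^2(\mu)$. There are $q_0>2$ and $C$, depending only on the data, such that $\|h\|_{q_0,\mu}^2\le C\cQ(h)$ for all $h\in W$.
\end{lemma}
\begin{proof}
Put $\theta=\min\{p,1\}/(r-1)$ and $q_0=2(1-\theta)+r\theta$. By H\"older's inequality and \eqref{eq-hardy},
\[
\int|h|^{q_0}d\mu\le C\int|h|^{q_0}\Phi^{1+\min\{p,1\}}
\le C\Big(\int h^2\Phi\Big)^{1-\theta}\Big(\int|\Phi h|^r\Big)^\theta\le C\cQ(h)^{q_0/2}.
\]
Thus the Hilbert space $W$ embeds in $L^2(\mu)$, and $\cQ$ is closed. If $h\in L^2(\mu)$ is orthogonal to $\Phi^{-1}C_c^\infty(\Omega)$, then $h\Phi^p=0$. Hence $W$ is dense.

Let $f=\Phi h\in V$. Since $\Phi h_+=f_+$, we have $\cQ(h_+)\le\cQ(h)$. Also $\Phi\min\{h,1\}=f-g$ with $g=(f-\Phi)_+\in V$, and by \eqref{eq-cross},
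\[
\cE(f-g,g)=\int g+\cE(f-\Phi,g)-\cE(g)\ge0 .
\]
So $\cQ(\min\{h,1\})\le\cQ(h)$, and the form is Markovian.
\end{proof}

Let $\cA\ge0$ be the self-adjoint operator of $\cQ$ in $L^2(\mu)$, that is, $\cA h=\Phi^{-p}L(\Phi h)$. The semigroup $P_\tau=e^{-\tau\cA}$ is positive and contractive in every $L^q(\mu)$. By Varopoulos' theorem \cite[Theorem 2.4.2]{Da}, Lemma \ref{lem-sob} implies
\begin{equation}\label{eq-ultra}
\|P_\tau f\|_\infty\le C\tau^{-\nu/q}\|f\|_{q,\mu}\qquad(\tau>0,\ q\ge1),\qquad \nu=\frac{q_0}{q_0-2}.
\end{equation}
If $a(x)$ is measurable and lies between two positive constants, then $a^{-1}\cA$ is the operator of the same form in $L^2(a\mu)$. So its semigroup also satisfies \eqref{eq-ultra}, with $C$ depending on those two constants.

\section{Weak Solutions and Global Harnack Inequality}

\subsection{Weak solutions and existence}
\begin{definition}\label{def-weak}
A weak solution of \eqref{eq-v} is a bounded non-negative function $v\in L^2_{\rm loc}([0,\infty);V)$ such that $u=v^p\in C([0,\infty);L^1(\Omega))$, $u(0)=u_0$, and $u_t+Lv=0$ as $V'$-valued distributions. We set $\T=\sup\{t:v(t)\not\equiv0\}$.
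\end{definition}

The next facts are standard, and (b) is the estimate of B\'enilan and Crandall \cite{BC}. We recall the proofs to make clear that $\partial\Omega$ plays no role.

\begin{lemma}\label{lem-exist}
There is a unique weak solution, and it has the following properties.
\begin{enumerate}[\rm(a)]
\item $v^{(p+1)/2}\in H^1_{\rm loc}((0,\infty);L^2(\Omega))$.
\item $t^{-\kappa}v(t)$ is non-increasing if $m<1$, and non-decreasing if $m>1$.
\item If $m>1$, then $\T=\infty$. If $m<1$, then $\T-t\le C\|v(t)\|_\infty^{p-1}$ for all $t\geq 0$.
\item In the setting of Theorem \ref{thm-4}, $v(t)$ is radially non-increasing.
\end{enumerate}
\end{lemma}
\begin{proof}
Two solutions satisfy $\frac d{dt}\|u-\tilde u\|_{V'}^2=-2\int(u-\tilde u)(v-\tilde v)\le0$, which gives uniqueness.

For bounded $f\ge0$ and $\tau>0$, the strictly convex functional
\[
\frac\tau2\cE(z)+\int\Big(\frac{|z|^{p+1}}{p+1}-fz\Big),\qquad z\in V\cap L^{p+1},
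\]
has a unique minimizer $z\ge0$, and $z^p+\tau Lz=f$. Testing with truncations gives $\|z^p\|_\infty\le\|f\|_\infty$ and $\int(z^p-\tilde z^p)_+\le\int(f-\tilde f)_+$. As $\tau\to0$, the functions $z$ form a minimizing family for the second integral, so $z^p\to f$ in $L^1$. By the Crandall--Liggett theorem \cite{CL}, the scheme $v_j^p+\tau Lv_j=v_{j-1}^p$, $v_0^p=u_0$, converges in $L^1$, locally uniformly in time. The limit is continuous in time and depends monotonically on $u_0$.

Testing the scheme with $v_j$ gives $\sum_j\tau\cE(v_j)\le C$, so the limit is a weak solution. Testing with $v_j-v_{j-1}$, for $j\ge2$, gives
\[
c\tau^{-1}\big\|v_j^{(p+1)/2}-v_{j-1}^{(p+1)/2}\big\|_2^2+\cE(v_j)\le\cE(v_{j-1}).
\]
Hence $\cE(v_j)\le C/(j\tau)$, and (a) follows by summation. For (b), compare $v$ with the solution $\lambda^{-\kappa}v(\lambda t)$, $\lambda>1$. If $m>1$, then (b) gives $\T=\infty$.

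Let $m<1$. Put $c=(1+\|\Phi\|_\infty)^{-p}$ and $a_0=\|v_0\|_\infty$, and define $a_j\geq0$ by $a_j^p+c\tau a_j=a_{j-1}^p$. If $v_{j-1}\le a_{j-1}(1+\Phi)$, then testing with $\zeta=(v_j-a_j\Phi-a_j)_+$ gives $\cE(\zeta)\le0$. So $v_j\le a_j(1+\Phi)$ for all $j$. In the limit, $v\le a(t)(1+\Phi)$ with $(a^p)'=-ca$, and $a$ vanishes at the time $Ca_0^{p-1}$. Starting from time $t$ gives (c).

Finally, let $f$ be radially non-increasing in the setting of (d). Symmetric decreasing rearrangement does not increase the functional, by \cite{AL} and the Hardy--Littlewood inequality. So the unique minimizer is radially non-increasing.
\end{proof}

By uniqueness, $v(t)\not\equiv0$ for every $t<\T$.

\subsection{Two-sided bounds}
Integrating the equation in time gives
\begin{equation}\label{eq-int}
\int_{t'}^{t}v(s)\,ds=Gu(t')-Gu(t).
\end{equation}
For $m<1$, combining \eqref{eq-int} with Lemma \ref{lem-exist}(b) yields pointwise inequalities of the kind introduced in \cite{BV,BII}:
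\begin{equation}\label{eq-point}
\frac{(t/\T)^\kappa}{\T-t}\,Gu(t)\le v(t)\le\frac{(t/t')^\kappa}{t-t'}\,Gu(t')\qquad(0<t'<t<\T).
\end{equation}

\begin{lemma}[Global Harnack inequality]\label{lem-ghp}
The function $h=v/\Phi$ lies between two positive constants on each compact interval $I\subset(0,\T)$. It belongs to $H^1(I;L^2(\mu))\cap L^2(I;D(\cA))$, and
\begin{equation}\label{eq-h}
ph^{p-1}h_t+\cA h=0 .
\end{equation}
\end{lemma}
\begin{proof}
We have $Gu\le\|u_0\|_\infty\Phi$, and $\int u(t)\Phi$ is continuous and positive on $I$. If $m<1$, both bounds now follow from \eqref{eq-point} and \eqref{eq-hopf}.

Let $m>1$. By Lemma \ref{lem-exist}(b) and \eqref{eq-int}, $tv(t)\le C\int_t^{2t}v\le C\Phi$. For the lower bound, put $t_1=\min I$, $N=1/(1-p)$ and $Z=\int_{t_1/2}^{t_1}(t_1-s)^Nv(s)\,ds$. Since $N-1=Np$, integration by parts and Jensen's inequality give
\[
LZ\ge-N\int_{t_1/2}^{t_1}\big((t_1-s)^Nv(s)\big)^p\,ds\ge-AZ^p .
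\]
By Lemmas \ref{lem-exist}(b) and \ref{lem-hopf}, $v(t)\ge cZ\ge c'\Phi$ on $I$.

Lemma \ref{lem-exist}(a) says that $h^{(p+1)/2}\in H^1(I;L^2(\mu))$. By the bounds just proved, the same holds for $h$. Testing \eqref{eq-v} with $\Phi k$, $k\in W$, gives $\int ph^{p-1}h_tk\,d\mu+\cQ(h,k)=0$ for almost every $t$. This proves the remaining claims.
\end{proof}

\section{H\"older Regularity of $v/\Phi$}

We begin with the estimate on which the rest of the paper depends.

\begin{lemma}[Oscillation in time]\label{lem-osc}
Let $B\ge1$, and let $k\in H^1(0,1;L^2(\mu))\cap L^2(0,1;D(\cA))$ satisfy $k(0)\in D(\cA)$ and
\[
|k|\le B,\qquad k_s\ge0,\qquad B^{-1}k_s-B\le\cA k\le Bk_s,\qquad \cA k(0)\ge-B .
\]
There are $C,\delta_0>0$, depending only on $B$ and the data, such that
\[
\|k(\delta)-k(0)\|_\infty\le\frac{C}{\log\log(1/\delta)}\qquad(0<\delta<\delta_0).
\]
\end{lemma}
\begin{proof}
Put $w=k-k(0)$ and $f=\cA k(0)+B\ge0$. Then $w$ is non-decreasing in $s$, $0\le w\le2B$, and
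\begin{equation}\label{eq-w}
\cA w\le Bw_s+B,\qquad w_s\le B(\cA w+f)=B(\cA k+B).
\end{equation}
Since $\int\cA k\,d\mu=\cQ(k,1)=\int k\Phi\,dx\le C$, we have $\int w(s)\,d\mu\le Cs$.

Fix a bounded $\rho_0\ge0$ with $\int\rho_0\,d\mu=1$. It suffices to estimate $\int\rho_0w(\delta)\,d\mu$ independently of $\rho_0$. For $\delta\le\tau\le\tau_0:=1/(2B)$, set
\[
\rho_\tau=P_\tau\rho_0,\qquad\phi_\tau=\sqrt{1+\rho_\tau}-1 .
\]
These are bounded elements of $W$, and $\phi_\tau^2\le\rho_\tau\le2\phi_\tau^2+1$.

\textbf{Step 1. Mean value inequality.} By \eqref{eq-w},
\[
\frac d{d\theta}P_\theta w(\delta+B\theta)=P_\theta(Bw_s-\cA w)(\delta+B\theta)\ge-B .
\]
Integrate over $(0,\tau)$ and use $\delta+B\tau\le2B\tau$. This gives $w(\delta)\le P_\tau w(2B\tau)+B\tau$. Consequently
\begin{equation}\label{eq-mean}
\int\rho_0w(\delta)\,d\mu\le2\int\phi_\tau^2\,w(2B\tau)\,d\mu+C\tau .
\end{equation}

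\textbf{Step 2. Logarithmic estimate.} Let $0<\e<1$. By \eqref{eq-w} and \eqref{eq-picone},
\[
\frac d{ds}\int\phi_\tau^2\log\Big(1+\frac w\e\Big)d\mu
\le B\int\frac{\phi_\tau^2(\cA w+f)}{w+\e}\,d\mu\le B\,E(\tau),
\]
where $E(\tau)=\cQ(\phi_\tau)+\e^{-1}\int\rho_\tau f\,d\mu$. We integrate over $0<s<2B\tau$, recalling that $w(0)=0$. By concavity, $\log(1+w/\e)\ge\frac w{2B}\log(1/\e)$. So \eqref{eq-mean} becomes
\begin{equation}\label{eq-scale}
\int\rho_0w(\delta)\,d\mu\le C\tau+\frac{C\tau E(\tau)}{\log(1/\e)}\qquad(\delta\le\tau\le\tau_0).
\end{equation}

\textbf{Step 3. Averaging over scales.} Let $\Theta(\xi)=\int_0^\xi\log(1+\eta)\,d\eta$, so that $0\le\Theta(\xi)\le\xi\log(1+\xi)$. By \eqref{eq-picone},
\[
\frac d{d\tau}\int\Theta(\rho_\tau)\,d\mu=-\cQ(\rho_\tau,\log(1+\rho_\tau))\le-4\cQ(\phi_\tau).
\]
We have $\int\rho_\delta\,d\mu\le1$, and $\rho_\delta\le C\delta^{-\nu}$ by \eqref{eq-ultra}. Therefore
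\[
\int_\delta^{\tau_0}\cQ(\phi_\tau)\,d\tau\le\tfrac14\log(1+C\delta^{-\nu}).
\]
Next, $\int\rho_\tau\cA k(0)\,d\mu=-\frac d{d\tau}\int\rho_\tau k(0)\,d\mu$, so that $\int_\delta^{\tau_0}\int\rho_\tau f\,d\mu\,d\tau\le3B$. Integrating \eqref{eq-scale} against $d\tau/\tau$, we obtain for small $\delta$
\[
\log\frac{\tau_0}\delta\int\rho_0w(\delta)\,d\mu\le C+C\,\frac{\log(1/\delta)+\e^{-1}}{\log(1/\e)} .
\]
The choice $\e=1/\log(1/\delta)$ finishes the proof.
\end{proof}

\begin{lemma}[Analyticity]\label{lem-an}
Let $h\in H^1(-2,1;L^2(\mu))\cap L^2(-2,1;D(\cA))$ solve \eqref{eq-h}, with $M^{-1}\le h\le M$. Assume that either $h_t\le M$ throughout or $h_t\ge-M$ throughout. Then $h$ extends holomorphically, with values in $L^\infty(\Omega;\mathbb C)$, to a disc $\{|t|<\eta\}$ on which $\|h\|_\infty\le2M$. The radius $\eta>0$ depends only on $M$ and the data.
\end{lemma}
\begin{proof}
All constants in this proof depend only on $M$ and the data. Write $a(t)=ph(t)^{p-1}$.

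\textbf{Step 1. Continuity.} Choose the sign so that $\pm h_t\le M$. For $t_0\in(-1,1)$, put $k(s)=\pm e^{\pm M^2s}h(t_0-s)$. Then
\[
k_s\ge0,\qquad \cA k=a(t_0-s)\,(k_s-M^2|k|).
\]
For almost every $t_0$ we also have $k(0)\in D(\cA)$ and $\cA k(0)=\mp a(t_0)h_t(t_0)\ge-C$. Lemma \ref{lem-osc} then bounds $\|h(t_0-\delta)-h(t_0)\|_\infty$. By continuity in $L^2(\mu)$, the bound extends to every $t_0$. Thus $h:[-1,1]\to L^\infty$ has a modulus of continuity depending only on $M$ and the data.

\textbf{Step 2. Linear estimates.} Let $q=2\nu+2$, $0<\ell\le1$ and $t'\in[-1,1]$. Let $A=a(t')^{-1}\cA$, and let $X_2,X_q$ be the complex $L^2$ and $L^q$ spaces of $(0,\ell)\times\Omega$ with the measure $dt\,d\mu$. Define
\[
\cS F(t)=\int_0^te^{-(t-s)A}F(s)\,ds,\qquad\cM F=\partial_t\cS F .
\]
Lamberton's theorem \cite{La} states that $\cM$ is bounded on $L^q$ of space-time, $1<q<\infty$, whenever the semigroup is bounded analytic in $L^2$ and contractive in all Lebesgue spaces. It applies to $A$ with the measure $a(t')\mu$. The bound is uniform over all symmetric sub-Markovian semigroups, since a direct sum of such semigroups is again one. Together with \eqref{eq-ultra} and H\"older's inequality in $s$, this gives
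\begin{equation}\label{eq-lin}
\|\cM\|_{X_2\to X_2}+\|\cM\|_{X_q\to X_q}\le C_0,\qquad
\sup_{0\le t\le\ell}\|\cS F(t)\|_\infty\le C_0\ell^{1/2}\|F\|_{X_q},
\end{equation}
with $C_0$ independent of $\ell$ and $t'$.

\textbf{Step 3. Higher integrability.} By Step 1, choose $\ell_0\le1$ such that, with $t_0=-\ell_0/2$, the function $b(t)=a(t_0+t)/a(t_0)$ satisfies $|1-b|\le1/(2C_0)$ on $(0,\ell_0)$. Use Step 2 with $\ell=\ell_0$ and $t'=t_0$. Put $z(t)=t\,h(t_0+t)$ and $F=z_t+Az\in X_2$. Then $z=\cS F$, and \eqref{eq-h} reads
\[
F=(1-b)\cM F+b\,h(t_0+\cdot).
\]
The Neumann series for this equation converges in both $X_2$ and $X_q$. Hence $\|F\|_{X_q}\le C$. It follows that $h_t$ and $\cA h$ are bounded in $L^q((-\ell_0/4,\ell_0/2)\times\Omega;dt\,d\mu)$.

\textbf{Step 4. A complex parameter.} Let $\ell\le\ell_0/4$, to be fixed below. By Step 3 there is $t_1\in(-\ell/2,-\ell/4)$ such that $h_1=h(t_1)\in D(\cA)$ and $\ell\|\cA h_1\|_{q,\mu}^q\le C$. Use Step 2 with $t'=t_1$. For real $\lambda\in[\frac12,2]$, put
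\[
z_\lambda(t)=h(t_1+\lambda t)-h_1,\qquad F_\lambda=\partial_tz_\lambda+Az_\lambda\qquad(0<t<\ell).
\]
By Step 3 there is $R$, \emph{independent of $\ell$}, such that $\|F_\lambda\|_{X_q}\le R$ and $\|Ah_1\|_{X_q}\le R/2$. Equation \eqref{eq-h} says that $F_\lambda$ is a fixed point of
\[
\mathcal T_\lambda F=\Big[1-\lambda^{-1}\big(1+\cS F/h_1\big)^{p-1}\Big]\cM F-Ah_1 .
\]
Now allow complex $\lambda$ with $|\lambda-1|<\eta_1\le\frac12$, and take $\ell$ so small that $MC_0R\ell^{1/2}\le\frac12$. By \eqref{eq-lin}, $\mathcal T_\lambda$ is then defined on the ball $\{\|F\|_{X_q}\le R\}$, and has Lipschitz constant at most $C(\eta_1+R\ell^{1/2})$ there. Fix $\eta_1$ and $\ell$ so that this is at most $\frac12$. Since $\|\mathcal T_\lambda0\|_{X_q}\le R/2$, the map is a contraction of the ball into itself.

The iterates $\mathcal T_\lambda^j0$ are holomorphic in $\lambda$ and converge uniformly. Their limit $\widehat F_\lambda$ is therefore holomorphic, and it equals $F_\lambda$ for real $\lambda$. Thus
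\[
h\big((1-\lambda)t_1\big)=h_1+\cS\widehat F_\lambda(-t_1)
\]
provides the required extension, with $\eta=\eta_1\ell/4$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm-1}}]
Part (i) is in Lemma \ref{lem-ghp}. For $t_\ast\in(0,\T)$, set
\begin{equation}\label{eq-resc}
\tilde h(t)=\varrho^{-\kappa}h(t_\ast+\varrho t),\qquad\varrho=\tfrac14\min\{t_\ast,\T-t_\ast\},\qquad -2<t<1 .
\end{equation}
This function solves \eqref{eq-h}. By Lemma \ref{lem-exist}(b), $\tilde h_t\le\kappa\tilde h$ if $m<1$, and $\tilde h_t\ge\kappa\tilde h$ if $m>1$. So Lemma \ref{lem-an} and Cauchy's estimates give (ii). In particular $u_t$ is bounded, and $v(t)=-Gu_t(t)\in V$ for every $t\in(0,\T)$.

For (iii) we use a nonlinear lower bound at the maximum, in the spirit of \cite{CV}. The constants below depend only on $n,\sigma,\Lambda,m$. Fix $t\in[\T/2,\T)$ and put
\[
H=\|h(t)\|_\infty,\qquad U=\{x\in\Omega:h(x,t)\le H/2\},\qquad D(x)=1+\int_U\Phi(y)K(x,y)\,dy .
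\]
The operator $R_\tau=\tau^{-1}\int_0^\tau S_\theta\,d\theta$ is sub-Markovian, and $R_\tau\le G/\tau$. By \eqref{eq-heat} its kernel is at most $C\tau K$. Since $\Phi-S_\theta\Phi\le\theta$, we have $\Phi\le\tau+R_\tau\Phi$. Also $\Phi\le\Phi\mathbf 1_U+2v/H$. By Jensen's inequality and \eqref{eq-point},
\[
(R_\tau v)^p\le Gu/\tau\le2^\kappa(\T-t)H\Phi/\tau .
\]
Therefore, for almost every $x$,
\[
\Phi(x)\le C\tau D(x)+\frac2H\Big(\frac{2^\kappa(\T-t)H\Phi(x)}\tau\Big)^{1/p}
\]
for all rational $\tau>0$, and hence for all $\tau>0$. Take $\tau=4^p2^\kappa(\T-t)(H\Phi(x))^{1-p}$. The last term is then $\Phi(x)/2$, and so
\[
D\ge c\,H^{p-1}\Phi^p/(\T-t).
\]
Let $3H/4<l<H$, and test the equation with $\zeta=(v-l\Phi)_+\not\equiv0$. By \eqref{eq-cross},
\[
-\int ph^{p-1}h_t\,\Phi^p\zeta=l\int\zeta+\cE(v-l\Phi,\zeta)\ge\frac H4\int D\zeta\ge\frac{cH^p}{\T-t}\int\Phi^p\zeta .
\]
Thus $-h_t\ge\beta H/(\T-t)$ on a subset of $\{h>l\}$ of positive measure, with $\beta=c/p$. Since $h$ is $C^1$ with values in $L^\infty$, we get
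\[
H(t-s)\ge l+\frac{\beta sH(t)}{\T-t}-o(s)\qquad(s\downarrow0),
\]
where $o(s)$ does not depend on $l$. Let $l\uparrow H(t)$. The locally Lipschitz function $H$ then satisfies $H'\le-\beta H/(\T-t)$ almost everywhere, which is (iii).
\end{proof}

For the regularity in space, we list the elliptic results that we need. Here $L=\FL$.
\begin{enumerate}[(E1)]
\item For balls $B\Subset B'\Subset\Omega$, $\alpha\ge0$ and $0<\alpha'<\alpha+2\sigma$, one has $\|Gf\|_{C^{\alpha'}(B)}\le C(\|f\|_{C^\alpha(B')}+\|f\|_\infty)$, where $C^0$ is read as $L^\infty$. The torsion function of $B_r$ is $c_{n,\sigma}(r^2-|x|^2)_+^\sigma$. See \cite{RS}.
\item If $\partial\Omega\in C^{1,1}$, then $\Phi\asymp d^\sigma$, and $\|Gf\|_{C^\sigma(\R^n)}+\|Gf/d^\sigma\|_{C^{\alpha_0}(\overline\Omega)}\le C\|f\|_\infty$ for some $\alpha_0>0$ \cite{RS}.
\item If $\partial\Omega\in C^\infty$ and $\alpha>0$, then $f\mapsto Gf/d^\sigma$ is bounded from $C_\ast^\alpha(\overline\Omega)$ to $C_\ast^{\alpha+\sigma}(\overline\Omega)$. For $\alpha,\alpha+\sigma,\alpha+2\sigma\notin\mathbb N$ this is proved in \cite{Gr1,AR}. The remaining values follow by real interpolation.
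\item If $\partial\Omega\in C^\infty$ and $P\in C^\infty(\overline\Omega)$, then $L(d^\sigma P\mathbf 1_\Omega)|_\Omega\in C^\infty(\overline\Omega)$ \cite{Gr2}.
\end{enumerate}

\begin{proof}[\textbf{Proof of Theorem \ref{thm-2}}]
\textbf{Step 1. Regularity.} By Theorem \ref{thm-1}, $u_t=\Phi^p(h^p)_t$ is analytic with values in $L^\infty$, and $v=-Gu_t$. So (i) follows from (E2).

The spaces $C^\alpha_\ast$, $\alpha>0$, are Banach algebras in which the spectrum of a function is its range. Hence, if $t\mapsto g(t)$ is analytic with values in such a space and $g$ is strictly positive, then $t\mapsto g(t)^p$ is analytic too. On interior balls $\Phi$ is bounded below, by comparison with the torsion function of a larger ball. Iterating (E1), we see that $t\mapsto v(t)$ is analytic with values in $C^j(\overline B)$ for all $j$ and all $B\Subset\Omega$. This proves interior smoothness.

Now let $\partial\Omega$ be smooth and put $g=v/d^\sigma$. Then
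\[
g=-d^{-\sigma}G\big[d^{\sigma p}(g^p)_t\big].
\]
By (E2), $g$ is strictly positive on $\overline\Omega$ and analytic with values in $C^{\alpha_0}(\overline\Omega)$. Note that $d^{\sigma p}\in C_\ast^{\sigma p}(\overline\Omega)$. By (E3), analyticity in $C_\ast^\alpha$ therefore implies analyticity in $C_\ast^{\min\{\alpha,\sigma p\}+\sigma}$. After finitely many steps we reach $\gamma=\sigma p+\sigma$. If $\sigma p$ is an integer, then $d^{\sigma p}$ is smooth and the iteration continues indefinitely. This proves (ii).

\textbf{Step 2. Optimality.} The function $t\mapsto g(x_0,t)$ is analytic and positive. It tends to $0$ as $t\uparrow\T$, by Theorem \ref{thm-1}(iii) if $m<1$, and by the bound $tv\le C\Phi$ if $m>1$. So its critical points form a discrete set. Fix a time $t$ outside this set. Choose coordinates in which $x_0=0$ and $e_n$ is the inner normal.

Suppose that a polynomial $P$ as in (iii) exists. Then $E=v-d^\sigma P\mathbf 1_\Omega$ satisfies $|E(x)|\le\omega(|x|)|x|^{\sigma p+2\sigma}$ on $\R^n$, with $\omega$ bounded and $\omega(0+)=0$. Fix an integer $N>\sigma p$. Since $y_n^{\sigma p}$ is not a polynomial, there is $\psi\in C_c^\infty(e_n+B_{1/2})$ which is orthogonal to all polynomials of degree at most $N$ and has $\int\psi\,y_n^{\sigma p}\,dy=1$. The vanishing moments give $|L\psi(y)|\le C(1+|y|)^{-n-2\sigma-N}$.

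For small $r$, the function $\psi_r=r^{-n}\psi(\cdot/r)$ is supported in $\Omega$. By dominated convergence,
\[
\int E\,L\psi_r=r^{-2\sigma}\int E(ry)L\psi(y)\,dy=o(r^{\sigma p}).
\]
By (E4) and Taylor's formula, $\int\psi_r\,L(d^\sigma P\mathbf 1_\Omega)=O(r^N)$. Adding, we get $\int\psi_rLv=o(r^{\sigma p})$. On the other hand, the equation gives
\[
\int\psi_rLv=-\int\psi_r\,d^{\sigma p}(g^p)_t=-r^{\sigma p}\big((g^p)_t(0,t)+o(1)\big).
\]
So $g_t(0,t)=0$, contrary to the choice of $t$.
\end{proof}

\section{Asymptotic Behaviour near Extinction}

\subsection{The extinction rate}
From now on $m<1$. Put
\[
Y(t)=\|u(t)\|_{V'}^2=\int u\,Gu,\qquad\bar v(t)=(\T-t)^{-\kappa}v(t).
\]
The first lemma is a variant of the convexity argument in \cite{BH}. By the Cauchy--Schwarz inequality, its hypothesis always holds with $\e=0$.

\begin{lemma}\label{lem-Y}
Let $0\le\e<1-m$. If $(\int uv)^2\le(1-\e)Y\,\cE(v)$ on $(0,\T)$, then
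\[
Y(t)\le Y(0)(1-t/\T)^{2/(1-m-\e)}.
\]
\end{lemma}
\begin{proof}
By Theorem \ref{thm-1}, $Y$ is smooth on $(0,\T)$, with $Y'=-2\int uv$ and $Y''=2(1+m)\cE(v)$. Hence
\[
YY''\ge\frac{1+m}{2(1-\e)}(Y')^2\ge\frac{1+m+\e}2(Y')^2 .
\]
So $Y^{(1-m-\e)/2}$ is convex. It is continuous on $[0,\T]$ and vanishes at $\T$.
\end{proof}

\begin{lemma}\label{lem-rate}
If $m>m_\ast$, then $\bar v$ is bounded. For any $m<1$, if $\bar v$ is bounded, then $c\Phi\le\bar v\le C\Phi$ on $[\T/4,\T)$.
\end{lemma}
\begin{proof}
Let $3\T/4\le t<\T$ and $t'=2t-\T$. By \eqref{eq-point},
\begin{equation}\label{eq-boot}
\bar v(t)\le C\,G[\bar v(t')^p].
\end{equation}
Since $Y$ is convex, $2\int v(t)^{p+1}=-Y'(t)\le Y(t')/(\T-t)$. By Lemma \ref{lem-Y} with $\e=0$, $\bar v$ is therefore bounded in $L^{p+1}$. If $m>m_\ast$, we can fix $0<\theta<\frac{2\sigma}n-\frac{p-1}{p+1}$. By \eqref{eq-boot} and \eqref{eq-G}, a uniform bound in $L^{q_1}$, $q_1\ge p+1$, implies one in $L^{q_2}$ with $1/q_2=(1/q_1-\theta)_+$. Finitely many steps lead to $L^\infty$.

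Suppose now that $\bar v$ is bounded. Then \eqref{eq-boot} and Lemma \ref{lem-ghp} give $\bar v\le C\Phi$. Fix $q>\max\{2,n/2\sigma\}$. By Lemma \ref{lem-exist}(c), \eqref{eq-boot} and \eqref{eq-G},
\[
c\le\|\bar v(t)\|_\infty^q\le C\int\bar v(t')^{pq}\le C\int\bar v(t')^p\Phi .
\]
By \eqref{eq-point} and \eqref{eq-hopf}, $\bar v(t')\ge cG[\bar v(t')^p]\ge c\Phi$ for all $t'\ge\T/2$. Earlier times are covered by Lemma \ref{lem-ghp}.
\end{proof}

\subsection{Stabilization}
For positive bounded $k\in D(\cA)$, let
\[
J(k)=\frac12\cQ(k)-\frac{p\kappa}{p+1}\int k^{p+1}d\mu,\qquad N(k)=\cA k-p\kappa k^p .
\]
Thus $N$ is the gradient of $J$ in $L^2(\mu)$. After division by $\Phi$, the nonlinearity is evaluated away from zero, where it is analytic. Simon's reduction \cite{Si} therefore applies in any open set.

\begin{lemma}[\L ojasiewicz--Simon inequality]\label{lem-LS}
Let $N(k_\ast)=0$, with $k_\ast$ between two positive constants, and let $\cB=\cA-p^2\kappa k_\ast^{p-1}$. There are $\vartheta\in(0,\frac12]$ and $\delta,C>0$ such that
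\[
|J(k)-J(k_\ast)|\le C\|N(k)\|_{2,\mu}^{1/(1-\vartheta)}+C\|N(k)\|_{2,\mu}^2
\]
for all $k\in D(\cA)$ with $\|k-k_\ast\|_\infty<\delta$. If $\ker\cB=\{0\}$, one may take $\vartheta=\frac12$.
\end{lemma}
\begin{proof}
Since $p>1$, we have $\|k\|_{2,\mu}\le C\|\Phi k\|_2$. So $W$ embeds compactly in $L^2(\mu)$, and $\cB$ has compact resolvent. Let $\Pi$ be the orthogonal projection onto $\ker\cB$. Let $X=\{k\in D(\cA):\cA k\in L^\infty\}$. This space embeds in $L^\infty$, because $\cA^{-1}f=G[\Phi^pf]/\Phi$.

We have $|e^{-s\cB}f|\le e^{Cs}P_s|f|$ and $k=e^{-\cB}k+\int_0^1e^{-s\cB}\cB k\,ds$. By \eqref{eq-ultra}, $\cB k\in L^\infty$ thus implies $k\in X$. Hence $\ker\cB\subset X$, and $\cB+\Pi$ is an isomorphism both from $D(\cA)$ to $L^2(\mu)$ and from $X$ to $L^\infty$. The analytic inverse function theorem gives an analytic map $\Xi$, from a neighbourhood of $0$ in $\ker\cB$ into $X$, with
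\[
\Xi(0)=k_\ast,\qquad N(\Xi(\xi))+\Pi(\Xi(\xi)-k_\ast)=\xi .
\]
Given $k$, take $\xi=\Pi(k-k_\ast)$ and $\Xi=\Xi(\xi)$. Then
\[
N(k)=N(k)-N(\Xi)+\Pi(k-\Xi)=(\cB+\Pi+b)(k-\Xi),
\]
where $b$ is a function with $\|b\|_\infty\le C\delta$. For small $\delta$ it follows that $\|k-\Xi\|_{D(\cA)}\le C\|N(k)\|_{2,\mu}$. So $\|N\|_{2,\mu}\le C\|N(k)\|_{2,\mu}$ along the segment from $k$ to $\Xi$. For the analytic function $j=J\circ\Xi$ we obtain
\[
|J(k)-j(\xi)|\le C\|N(k)\|_{2,\mu}^2,\qquad|\nabla j(\xi)|\le C\|N(k)\|_{2,\mu}.
\]
The finite-dimensional inequality of \L ojasiewicz, $|j(\xi)-j(0)|^{1-\vartheta}\le C|\nabla j(\xi)|$, completes the proof. If the kernel is trivial, then $\xi=0$ and this last step is not needed.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm-3}}]
\textbf{Step 1. Uniform estimates.} By Lemma \ref{lem-rate}, the functions \eqref{eq-resc} with $t_\ast\ge\T/2$ satisfy the hypotheses of Lemma \ref{lem-an} with a single $M$. This gives (i). In particular, $|u_t|\le C(\T-t)^\kappa$ and $|v_t|\le C(\T-t)^{\kappa-1}$. The estimate in (ii) follows from these bounds, (E2) and Theorem \ref{thm-1}. Its exponents are optimal because $v\ge c(\T-t)^\kappa d^\sigma$.

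\textbf{Step 2. Convergence.} Put $\tau=\log\frac{\T}{\T-t}$ and $k(\tau)=\bar v(t)/\Phi$. Then
\[
pk^{p-1}k_\tau+N(k)=0,\qquad\frac d{d\tau}J(k)=-\int pk^{p-1}k_\tau^2\,d\mu .
\]
By (i), the functions $k$, $1/k$, $k_\tau$, $k_{\tau\tau}$ and $\cA k$ are uniformly bounded for $\tau\ge\log2$. So $J(k)$ is bounded and the orbit is precompact in $L^2(\mu)$. If $z$ is the difference of two points of the orbit, then \eqref{eq-ultra} gives
\begin{equation}\label{eq-interp}
\|z\|_\infty\le\inf_{s>0}\big(\|P_sz\|_\infty+s\|\cA z\|_\infty\big)\le C\|z\|_{2,\mu}^{2/(2+\nu)}.
\end{equation}
Thus the orbit is precompact in $L^\infty$ as well. Choose $\tau_i\to\infty$ such that $\|N(k(\tau_i))\|_{2,\mu}\to0$ and $k(\tau_i)\to k_\ast$ uniformly. Then $N(k_\ast)=0$, so $\vp=\Phi k_\ast$ solves the stationary equation. Moreover, $D(\tau)=J(k(\tau))-J(k_\ast)$ decreases to $0$.

If $D$ vanishes at a finite time, then $k=k_\ast$ from that time on. Otherwise, as long as $\|k-k_\ast\|_\infty<\delta$, Lemma \ref{lem-LS} and the boundedness of $N(k)$ give
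\[
-(D^\vartheta)'\ge c\|k_\tau\|_{2,\mu},\qquad D'\le-cD^{2-2\vartheta}.
\]
By the first inequality and \eqref{eq-interp}, the orbit never leaves this neighbourhood after a large $\tau_i$, and $\|k-k_\ast\|_{2,\mu}\le CD^\vartheta$. By the second inequality and \eqref{eq-interp}, $\|k-k_\ast\|_\infty\le C\tau^{-\e}$. In the non-degenerate case $\vartheta=\frac12$, and the decay is exponential.

\textbf{Step 3. The linearized rate.} Assume non-degeneracy, and put $z=k-k_\ast$. The operator $\mathcal L=(pk_\ast^{p-1})^{-1}\cB$ is self-adjoint in $L^2(k_\ast^{p-1}\mu)$, and its eigenvalues are the numbers $\lambda$ in (iii). We have
\[
z_\tau+\mathcal Lz=F,\qquad|F|\le C|z|(|z|+|z_\tau|).
\]
Suppose that $\|z\|_\infty\le Ce^{-\alpha\tau}$, where $\alpha>0$ and $3\alpha/2\ne\lambda_+$. Since $z_{\tau\tau}$ is bounded, Taylor's formula gives $\|z_\tau\|_\infty\le Ce^{-\alpha\tau/2}$. So $\|F\|_\infty\le Ce^{-3\alpha\tau/2}$. Integrate the positive spectral part of the equation forward in time, and the negative part backward from $\tau=\infty$. This gives
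\[
\|z\|_{2,\mu}\le Ce^{-\alpha'\tau},\qquad\alpha'=\min\{\lambda_+,3\alpha/2\}.
\]
By Duhamel's formula and \eqref{eq-ultra},
\[
\|z(\tau+1)\|_\infty\le C\|z(\tau)\|_{2,\mu}+C\sup_{[\tau,\tau+1]}\|F\|_\infty\le Ce^{-\alpha'\tau}.
\]
Start with the exponent from Step 2, decreased if necessary so that $(3/2)^i\alpha\neq\lambda_+$ for all $i$. After finitely many repetitions we reach $\lambda_+$.
\end{proof}

\subsection{Concentration below the Sobolev exponent}
The last theorem rests on a quantitative form of the Pohozaev obstruction.

\begin{lemma}\label{lem-poh}
Let $n,L,m,\Omega$ be as in Theorem \ref{thm-4}. There is $\e\in(0,1-m_\ast)$ such that
\[
\Big(\int z^{p+1}\Big)^2\le(1-\e)\,\|z^p\|_{V'}^2\,\cE(z)
\]
for all bounded, radially non-increasing $z\in V$. For $m\le m_\ast/2$, the number $\e$ depends only on $n$ and $\sigma$.
\end{lemma}
\begin{proof}
The constants $c,C$ below depend only on $n,\sigma$. Normalize $\cE(z)=1$. Put $f=z^p/\|z^p\|_{V'}$ and $\delta^2=\cE(Gf-z)$, so that $\int fz=1-\delta^2/2$. It suffices to bound $\delta$ from below.

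For $1<\lambda\le2$, let $f_\lambda(x)=f(\lambda x)$ and $\tilde f=\lambda^{n/(1+m)}f_\lambda$. Then $\|\tilde f\|_{1+m}=\|f\|_{1+m}$, and H\"older's inequality gives $\int\tilde fz\le\int fz$. Testing $\tilde f$ against $(Gf)(\lambda\,\cdot)\in V$ gives
\[
\|\tilde f\|_{V'}^2\ge\lambda^\theta,\qquad\theta=\frac{2n}{1+m}-n-2\sigma>0 .
\]
Consequently,
\begin{equation}\label{eq-poh}
\lambda^\theta-1\le2\int(\tilde f-f)(Gf-z)+\|\tilde f-f\|_{V'}^2\le\delta^2+2\|\tilde f-f\|_{V'}^2 .
\end{equation}

Write $f=\int\mathbf 1_{B_r}\,d\pi(r)$ with a measure $\pi\ge0$ and $B_r\subset\Omega$. Then $f-f_\lambda=\int\mathbf 1_{A_r}\,d\pi(r)$, where $A_r=B_r\setminus B_{r/\lambda}$. By \eqref{eq-heat}, the kernel of $G$ is at most $C|x-y|^{2\sigma-n}$. Also, $G\mathbf 1_{B_s}$ dominates the torsion function of $B_s$. So for $r\le s$,
\begin{equation}\label{eq-balls}
\int_{A_r}G\mathbf 1_{A_s}\le C|A_r||A_s|^{2\sigma/n}\le C(\lambda-1)^{1+2\sigma/n}r^ns^{2\sigma},\qquad
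\int_{B_r}G\mathbf 1_{B_s}\ge cr^ns^{2\sigma}.
\end{equation}
Integrating against $d\pi(r)\,d\pi(s)$ gives $\|f-f_\lambda\|_{V'}^2\le C(\lambda-1)^{1+2\sigma/n}$. Since $0\le f_\lambda\le f$, we also have $\|\tilde f-f_\lambda\|_{V'}\le C(\lambda-1)$. Now \eqref{eq-poh} becomes
\[
\delta^2\ge\theta\log\lambda-C(\lambda-1)^{1+2\sigma/n}.
\]
Choose $\lambda$ close to $1$. For $m\le m_\ast/2$, the number $\theta$ is bounded below in terms of $n$ and $\sigma$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm-4}}]
We have $\frac2{1-m-\e}\ge2p\kappa+2\e$. So Lemmas \ref{lem-exist}(d), \ref{lem-poh} and \ref{lem-Y} give
\begin{equation}\label{eq-fast}
Y(t)\le C(\T-t)^{2p\kappa+2\e}.
\end{equation}
If $\bar v$ were bounded, Lemma \ref{lem-rate} would give $Y\ge c(\T-t)^{2p\kappa}$, contradicting \eqref{eq-fast}.

For the second assertion, let $\e=\e(n,\sigma)$ be the constant of Lemma \ref{lem-poh} for $m\le m_\ast/2$. Put $C_\ast=\max\{2/m_\ast,(n+2\sigma)/\e\}$ and assume $C_\ast m<\alpha\le1$. Then $m<m_\ast/2$ and $\kappa\le2m$.

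Suppose that $[v(t_i)]_{C^{0,\alpha}(B_r)}$ is bounded along a sequence $t_i\uparrow\T$. By Lemma \ref{lem-exist}(c) and (d), $M_i=v(0,t_i)\ge c(\T-t_i)^\kappa$. By the H\"older bound, $v(t_i)\ge M_i/2$ on the ball of radius $cM_i^{1/\alpha}$ about $0$. The second inequality in \eqref{eq-balls} then gives
\[
Y(t_i)\ge cM_i^{2p+(n+2\sigma)/\alpha}\ge c(\T-t_i)^{2p\kappa+(n+2\sigma)\kappa/\alpha}.
\]
Comparing with \eqref{eq-fast}, we find $\alpha\le(n+2\sigma)\kappa/(2\e)\le C_\ast m$, a contradiction.
\end{proof}

\end{document}
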